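# Quantum integrability of spin Ruijsenaars–Schneider models and multiplicative quiver varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We quantise the Hamiltonians of the trigonometric spin Ruijsenaars–Schneider system, extend them to arbitrary quivers, and prove that they are complete. The basic case consists of explicit commuting operators on the multiplicity spaces $\operatorname{Hom}(V_\nu,V_\lambda\otimes V_\mu)$ of $U_q(\mathfrak{gl}_n)$. We show that they have a cyclic vector for all weights, whenever $q$ is not a root of unity and also in every fusion category. For real $q>0$, $q\ne1$, their joint spectrum is simple. For $q=e^{\pi i/\ell}$, a one-parameter deformation is self-adjoint with simple spectrum. This gives orthonormal bases of $SU(n)$ conformal blocks in every genus and at every level. The proof uses the classical spinless Ruijsenaars–Schneider space and its self-duality.

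## 1. Introduction

The phase space of the trigonometric spin Ruijsenaars–Schneider (RS) system of Krichever and Zabrodin [KZ] is an open part of a multiplicative quiver variety (MQV). This was shown for the framed Jordan quiver in [CF], and for framed cyclic quivers in [F]. The Hamiltonians of those papers have the form $\operatorname{tr}(g_1(1+\eta g_2))^j$, where $g_2$ is a moment map and $\eta$ is a spectral parameter. They generate the same functions as the coefficients of
$$\det\big(y+g_1(1+xg_2)\big).\tag{1.1}$$
A pair $(g_1,g_2)$ is available whenever a group valued moment map is a product. This happens at the vertices of any quiver and on any pair of pants in a surface. We ask whether (1.1) can be quantised in this generality, and whether the quantum Hamiltonians are *complete*, in the sense that their eigenvalues determine the state.

Several parts of this picture are known. Jordan quantised MQVs [J]. Arutyunov and Hardi realised spin RS models as Coulomb branches [AH], and with Klabbers they constructed commuting quantum Hamiltonians for the trigonometric model [AHK]. With one spin component, the eigenfunctions are Macdonald polynomials [EK]. In general, the obstacle to completeness is that tensor products have multiplicities, which Casimir operators cannot separate. At $q=1$ the Gaudin Hamiltonians supply the missing labels, by a theorem of Mukhin, Tarasov and Varchenko [MTV1]; see also [FFR]. For $n=2$ there are no multiplicities, which is why $SU(2)$ conformal blocks have a basis of admissible colourings [BHMV]. We know of no result that supplies the labels for all weights of $U_q(\mathfrak{gl}_n)$ at a given $q\neq1$, or for fusion multiplicities in arbitrary rank.

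We obtain such a result here.

- The quantum coefficients of (1.1) generate a maximal commutative algebra on every multiplicity space, including fusion multiplicity spaces. For $q>0$ their joint spectrum is simple (Theorem 5.1).
- For $q>0$, every quiver therefore carries a quantum integrable system with simple spectrum. The spin RS model is a special case, with any number of particles and spins (Corollary 5.2).
- For $q=e^{\pi i/\ell}$, a deformation of these operators is self-adjoint with simple spectrum (Theorem 5.3). This yields orthonormal bases of all $SU(n)$ conformal blocks (Corollary 5.4).

Commutativity comes from the usual transfer matrix technique, and the new point is completeness. We realise a multiplicity space as the pairing of two modules over a double affine Hecke algebra. Each module is a vector bundle near the relevant points of a subvariety of the *classical* spinless RS space. The two modules are exchanged by the self-duality of that space.

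Some ingredients are borrowed. The link between spin chains and classical RS Lax matrices appears in [GK, BLZZ], and recursions for fused transfer matrices are used in [MN]. The link between Hecke algebras and these phase spaces is due to [EG, O]. At $q=1$, related modules are studied in [MTV2, B]. The operators of Theorem 5.3 are double row transfer matrices in the sense of [S, MeN].

The paper is organised as follows. Section 2 defines the Hamiltonians and recalls the algebras that we need. Section 3 deforms the Hamiltonians to central elements of the double affine Hecke algebra. Section 4 identifies their spectrum inside the RS space. Section 5 contains the main theorems. The calculations with braids are collected in Appendix A.

### 1.1. Notations

We fix $n\ge2$ and $q\in\mathbb C^\times$, and put $t=q^2$. Morphisms are composed from right to left, and identity factors are omitted. We write $c_{A,B}:A\otimes B\to B\otimes A$ for a braiding, $D_{A,B}=c_{B,A}c_{A,B}$ for the double braiding, and $\operatorname{tr}_W$ for the right partial quantum trace. The elementary symmetric functions are denoted $e_j$.

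## 2. Preliminaries

### 2.1. Tensor categories

We treat two cases together.

**(G)** The parameter $q$ is not a root of unity, and $\mathcal C$ is the category of finite-dimensional type one $U_q(\mathfrak{gl}_n)$-modules. All dominant weights are called admissible.

**(R)** The parameter $t$ is a primitive $\ell$-th root of unity with $\ell>n$, and $\mathcal C$ is the quotient of the category of tilting modules by negligible morphisms. A dominant weight is admissible if $\lambda_1-\lambda_n\le\ell-n$.

If $\ell=n+1$, all multiplicities are at most one. So we assume $\ell\ge n+2$ in the proofs.

In both cases $\mathcal C$ is a semisimple ribbon category whose simple objects $V_\lambda$ are indexed by admissible weights. Let $V$ be the vector representation. We use the following standard facts [W1, W2, AP, LR].

1. The braiding $T=c_{V,V}$ satisfies $T-T^{-1}=q-q^{-1}$ and $\operatorname{tr}_VT=q^n$. The Hecke algebra $\mathsf H$ on $m$ strands surjects onto $\operatorname{End}(V^{\otimes m})$.
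2. The object $V_\lambda\otimes V$ is the sum of the admissible $V_{\lambda+\epsilon_i}$. On this summand $D_{V_\lambda,V}$ acts by $t^{\lambda_i+1-i}$.
3. The set $A_\lambda=\{q^{n-1}t^{\lambda_i+1-i}\}$ has $n$ distinct elements. For an exterior power $W=\Lambda^k$ or a symmetric power $W=S^k$ of $V$, the scalar $\operatorname{tr}_WD_{V_\lambda,W}$ is the character of $W$ at $A_\lambda$.
4. We have $\Lambda^{n+1}=0$. In case (R) we also have $S^{\ell-n+1}=0$.
5. For $q>0$ and for $q=e^{\pi i/\ell}$, the category is unitary, and the cap $W\otimes W^*\to\mathbb 1$ is adjoint to the cup. We have $c_{A,B}^\dagger=c_{B,A}$ in the first case and $c_{A,B}^\dagger=c_{A,B}^{-1}$ in the second.

In case (R) we only use powers with $k<\ell$, so they are cut out by idempotents of the Hecke algebra. We write $\mathsf a_k$ for the antisymmetriser.

On $M\otimes V^{\otimes m}$, let $T_a$ braid the $a$-th and $(a+1)$-st copies of $V$. Put $Y_1=D_{M,V}$ and $Y_{a+1}=T_aY_aT_a$. These operators define an action of the affine Hecke algebra $\mathsf H^Y$. For $M=\mathbb 1$, the $Y_a$ become the Jucys–Murphy elements $J_a\in\mathsf H$. The $\mathsf H^Y$-module
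$$\mathcal P_{\nu/\lambda}=\operatorname{Hom}(V_\nu,V_\lambda\otimes V^{\otimes m})$$
has a basis indexed by the paths of admissible weights from $\lambda$ to $\nu$. Here $Y_a$ acts by $t^c$, where $c$ is the content of the box added at step $a$. Different paths give different sequences of eigenvalues. The $T_a$ act by the seminormal formulas, which are rational in $q$.

### 2.2. The Hamiltonians

For $F\in\operatorname{End}(M\otimes W)$ and $G\in\operatorname{End}(W^*\otimes N)$, put
$$\langle F,G\rangle=\mathrm{cap}\circ(F\otimes G)\circ\mathrm{cup}\in\operatorname{End}(M\otimes N).$$
On $(V^*)^{\otimes k}\otimes N$, number the strands starting from $N$. The braidings $T'_a$ and the elements $Y_1'=D_{V^*,N}$, $Y'_{a+1}=T'_aY'_aT'_a$ again satisfy the affine Hecke relations. We define
$$\Theta_{k,j}=\big\langle D_{M,\Lambda^k},\ e_j(Y_1'^{-1},\dots,Y_k'^{-1})\big\rangle,\qquad 0\le j\le k\le n.\tag{2.1}$$
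These operators are natural in $M$ and $N$. In particular, for $M=V_\lambda$ and $N=V_\mu$ they act on
$$\mathcal H=\operatorname{Hom}(V_\nu,V_\lambda\otimes V_\mu).$$

In the classical limit, $D_{M,V}$ and $Y_1'^{-1}$ become the holonomies $g_1$ and $g_2$ around $M$ and $N$. Then $\Theta_{k,j}$ becomes the coefficient of $x^jy^{n-k}$ in (1.1).

By formula (A.4) below, $\Theta_{k,0}$, $\Theta_{k,k}$ and $\Theta_{n,j}$ act on $\mathcal H$ by fixed nonzero multiples of
$$e_k(A_\lambda),\qquad e_k(A_\nu),\qquad e_n(A_\lambda)\,e_j(A_\mu).\tag{2.2}$$
This leaves $(n-1)(n-2)/2$ further operators.

### 2.3. The double affine Hecke algebra

Let $\mathbb H$ be generated by $\mathsf H^Y$ and commuting invertible elements $X_1,\dots,X_m$, with relations
$$T_aX_aT_a=X_{a+1},\qquad T_aX_b=X_bT_a\ \ (b\ne a,a+1),\qquad \pi X_a=X_{a+1}\pi .$$
Here $\pi=Y_1T_1\cdots T_{m-1}$, and indices in the last relation are read modulo $m$. This is the double affine Hecke algebra of $GL_m$ with trivial shift parameter. Let $\mathsf H^X$ be the subalgebra generated by the $T_a$ and the $X_a^{\pm1}$. We need the following facts [C].

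- We have $\mathbb H=\mathbb C[X^{\pm1}]\otimes\mathsf H^Y$, and $Z=\mathbb C[X^{\pm1}]^{S_m}$ is central.
- There is an anti-involution $\varpi$ that fixes each $T_a$ and exchanges $X_a$ and $Y_a$.
- The localisation $\mathbb H_{\rm loc}=\mathbb C(X)\otimes\mathsf H^Y$ is isomorphic to $\mathbb C(X)[\mathbb Z^m]\rtimes S_m$, with commutative first factor. The simple reflections are $\mathbb C(X)$-multiples of $\phi_a=T_a-(q-q^{-1})(1-X_a/X_{a+1})^{-1}$, and $\pi$ is a translation times an $m$-cycle.

Write $z_a$ for $X_a$ viewed as a variable, and put
$$R_a(u)=\frac{T_a-uT_a^{-1}}{1-u}.$$
These elements satisfy the Yang–Baxter equation, and $R_a(u)R_a(u^{-1})$ is a scalar. On $\mathbb H_{\rm loc}=\mathbb C(z)\otimes\mathsf H^Y$, left multiplication by $\phi_a$ is $R_a(z_{a+1}/z_a)\,s_a$, where $s_a$ exchanges $z_a$ and $z_{a+1}$. Hence left multiplication by $\phi_{m-1}\cdots\phi_1\pi$ is the $\mathbb C(z)$-linear operator
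$$R_{m-1}(z_m/z_{m-1})\cdots R_1(z_m/z_1)\,\pi .\tag{2.3}$$

**Lemma 2.1.** *Let $E\ne0$ be a finite-dimensional $\mathbb H$-module. Suppose that all eigenvalues of the $X_a$ lie in $\{t^i:i\in I\}$, where $I$ is an interval of integers, with $|I|\le\ell-2$ in case (R). Then $\dim E\ge m!$.*

*Proof.* For a word $\mathbf i\in I^m$, let $f(\mathbf i)$ be the dimension of the corresponding generalised eigenspace. Characters of affine Hecke algebras satisfy the Serre relations [A, Gr]. By the assumption on $I$, the function $f$ is therefore a linear form on $U(\mathfrak n)$, where $\mathfrak n$ consists of the strictly upper triangular matrices of size $|I|+1$. The element $\pi$ shows that $f$ is invariant under rotation of words. So $f$ is a trace on $U(\mathfrak n)$.

By symmetrisation, traces of a given weight correspond to polynomials of that weight on $\mathfrak n$ that are invariant under the unipotent group. The orbit of a regular $e\in\mathfrak n$ is $e+[\mathfrak n,\mathfrak n]$. Thus these polynomials depend only on the superdiagonal entries, and a trace of a given weight is unique up to a scalar. The form taking the value $1$ on every word is such a trace. Hence $f(\mathbf i)$ depends only on the multiplicities $m_i$ of the letters.

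The only simple module of an affine Hecke algebra on $r$ strands with a single given eigenvalue has dimension $r!$ [GV]. So the value of $f$ on a sorted word is divisible by $\prod m_i!$. There are $m!/\prod m_i!$ words with these multiplicities. ∎

## 3. Transfer matrices

Fix admissible $\lambda,\nu$ with $m=|\nu|-|\lambda|\ge1$ and $\mathcal P=\mathcal P_{\nu/\lambda}\neq0$.

We need partial traces at the level of $\mathsf H^Y$ itself. Consider tangles with $m$ upward strands around a pole $M$, modulo the skein relations in §2.1(1). They form the algebra $\mathsf H^Y\otimes\mathrm{Sk}$, where $\mathrm{Sk}$ is the commutative algebra of closed curves around the pole [T1, BSW]. We evaluate $\mathrm{Sk}$ on $V_\lambda$. The expressions below then have coefficients in $\mathsf H^Y$, and they act on $\mathcal P$ by the same formulas read in $\mathcal C$.

Let $(W_k,\gamma)$ stand for $(\Lambda^k,t)$ or $(S^k,t^{-1})$. For $W=W_k$, put
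$$R_W(u)=\frac{c_{W,V}-u\,c_{V,W}^{-1}}{1-u}:W\otimes V\to V\otimes W,$$
and define
$$\mathcal K_W(x)=R_W(x/z_m)\cdots R_W(x/z_1)\,D_{M,W}\,c_{V^{\otimes m},W},\qquad \tau_W(x)=\operatorname{tr}_W\mathcal K_W(x).$$
The factor $R_W(x/z_a)$ moves $W$ across the $a$-th strand. As a function of $x$, the operator $\tau_W(x)$ has at most simple poles, at the points $z_a$. Its value at infinity is the character $\chi_W$ of $W$ at $A_\lambda$. We define $h_a$ by $z_ah_a=\operatorname{Res}_{x=z_a}\tau_V(x)$.

**Lemma 3.1.** *The operator $\tau_W(x)$ commutes with left multiplication by each $\phi_a$. The operator $h_m$ is $(1-t)q^{n-1}$ times (2.3), and*
$$\tau_{W_k}(x)=\chi_{W_k}+\sum_{a=1}^m\frac{z_a\,\tau_{W_{k-1}}(\gamma z_a)\,h_a}{x-z_a}.\tag{3.1}$$

The proof is in §A.2.

**Proposition 3.2.** *The $h_a$ commute. The coefficients of the polynomial $\prod_a(1-x/z_a)\,\tau_W(x)$ are central elements of $\mathbb H$.*

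*Proof.* By (2.3), $h_m$ is left multiplication by an element of the commutative algebra $\mathbb C(X)[\mathbb Z^m]$. The other $h_a$ are its $S_m$-conjugates, so they have the same property. By (3.1) and induction on $k$, so does each coefficient. The coefficients also commute with the $\phi_a$, so they are central in $\mathbb H_{\rm loc}$. By construction they lie in $\mathbb C[z^{\pm1}]\otimes\mathsf H^Y=\mathbb H$. ∎

Consider the module
$$\Delta=\mathbb H\otimes_{\mathsf H^Y}\mathcal P=\mathbb C[z^{\pm1}]\otimes\mathcal P=\mathsf H^X\otimes_{\mathsf H}\mathcal P .$$
It is free over $Z$, of rank $m!\dim\mathcal P$. Let $\mathcal B\subset\operatorname{End}_{\mathbb H}\Delta$ be generated by $Z$ and by the central elements coming from $W=\Lambda^1,\dots,\Lambda^n$.

Now let $\mu$ be an admissible partition of $m$. The space $S=\operatorname{Hom}(V^{\otimes m},V_\mu)$ is a simple right $\mathsf H$-module. We let $X_a$ act on it by $J_a$. Composition of morphisms gives
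$$\mathcal H=S\otimes_{\mathsf H}\mathcal P=S\otimes_{\mathsf H^X}\Delta,\tag{3.2}$$
so $\mathcal B$ acts on $\mathcal H$.

**Lemma 3.3.** *The image of $\mathcal B$ in $\operatorname{End}\mathcal H$ is the algebra generated by the $\Theta_{k,j}$.*

The proof is in §A.3.

## 4. The spectrum inside the RS phase space

### 4.1. A Lax matrix

Define an $m\times m$ matrix $L$, a diagonal matrix $X$, a column $v$ and a row $w$ by
$$L_{ab}=\frac{z_bh_b}{z_b-tz_a},\qquad X=\operatorname{diag}(z_a),\qquad v=(1,\dots,1)^{\top},\qquad w=(z_bh_b)_b .$$
They satisfy
$$LX-tXL=vw.\tag{4.1}$$
Up to normalisation, this is the moment map equation of the spinless RS system with $m$ particles [F, §4].

Let $\Omega$ be the region where all $|z_{a+1}/z_a|$ are sufficiently small.

**Proposition 4.1.** *For $z\in\Omega$, the $h_a$ are invertible and have simple joint spectrum on $\mathcal P$. At each joint eigenvalue the following hold.*

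1. *The matrix $L$ is diagonalisable. Its eigenvalues are the numbers $q^{n-1}t^c$, where $c$ runs over the contents of the boxes of $\nu/\lambda$.*
2. *The vector $v$ lies in the sum of the eigenspaces with eigenvalue in $A_\lambda$.*
3. *The covector $w$ vanishes on the eigenspace of $b$ whenever $tb\in A_\lambda$.*

*Proof.* We have $R(0)=T$ and $R(\infty)=T^{-1}$. So as all $z_{a+1}/z_a$ tend to zero, $h_a$ tends to $(1-t)q^{n-1}Y_a$. This proves the first assertion. In the same limit, $L$ becomes triangular with diagonal entries $q^{n-1}Y_a$.

Let $u_k$ be the column with entries $\tau_{\Lambda^k}(tz_a)$. Formula (3.1) gives
$$\tau_{\Lambda^k}(x)=e_k(A_\lambda)+w(x-X)^{-1}u_{k-1},\qquad u_k=e_k(A_\lambda)\,v-Lu_{k-1},\tag{4.2}$$
with $u_0=v$. Since $\Lambda^{n+1}=0$ and the $h_a$ are invertible, we get $u_n=0$. That is,
$$\prod_{a\in A_\lambda}(a-L)\,v=0 .\tag{4.3}$$

*Case (R).* Let $\omega_k$ be the row with entries $z_ah_a\tau_{S^k}(z_a/t)$. Formula (3.1) gives $\omega_k=\chi_{S^k}w+t\,\omega_{k-1}L$, with $\omega_0=w$. Since $S^{\ell-n+1}=0$, we get $\omega_{\ell-n}=0$. Let $A'$ be the complement of $A_\lambda$ in $q^{n-1}t^{\mathbb Z}$. Then
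$$\sum_k\chi_{S^k}u^k\equiv\prod_{a\in A_\lambda}(1-au)^{-1}\equiv\prod_{a'\in A'}(1-a'u)\pmod{u^\ell},$$
and therefore
$$w\prod_{a'\in A'}(tL-a')=0.\tag{4.4}$$
By (4.3) and (4.4), we can write $v=\sum v_a$ and $w=\sum w_b$ with $Lv_a=av_a$ and $w_bL=bw_b$, where $a\in A_\lambda$ and $tb\in A'$. In particular, $a\ne tb$ and $a^\ell=(tb)^\ell$. From (4.1),
$$L^\ell X-XL^\ell=\sum_{i=0}^{\ell-1}L^{\ell-1-i}\,vw\,(tL)^i=\sum_{a,b}\frac{a^\ell-(tb)^\ell}{a-tb}\,v_aw_b=0 .$$
So $L^\ell$ is a diagonal matrix. Since $L^\ell v=q^{(n-1)\ell}v$, it is a scalar. Thus $L$ is diagonalisable with eigenvalues in a fixed finite set, and the triangular limit determines them. This proves (1). Statements (2) and (3) are (4.3) and (4.4).

*Case (G).* Let $C$ be the set of eigenvalues listed in (1). Consider the identities
$$\prod_{b\in C}(L-b)=0,\qquad w\prod_{b\in C,\ tb\notin A_\lambda}(L-b)=0$$
between operators on $\mathcal P$. In the path basis they are rational in $q$ and $z$, and regular when $q$ is not a root of unity. They hold when $t$ is a primitive $\ell$-th root of unity with $\ell$ large, by the previous case. Hence they hold identically. Together with (4.3) and the triangular limit, they give (1)–(3). ∎

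### 4.2. The coordinate ring

Fix a diagonal matrix $L$ with the eigenvalues in Proposition 4.1(1). Let $U_b$ be its eigenspaces, and put $G=\prod_bGL(U_b)$. Let $\widetilde{\mathcal L}$ be the variety of triples $(X,v,w)$, with $X$ invertible, that satisfy (4.1) and conditions (2), (3) of that proposition. Put
$$\mathcal L=\widetilde{\mathcal L}/\!\!/G .$$

In blocks, (4.1) reads $(a-tb)X_{ab}=v_aw_b$. If $a\ne tb$, this determines $X_{ab}$. If $a=tb$, both sides vanish by (2) and (3). So **$\widetilde{\mathcal L}$ is an open subset of a vector space**, and $\mathcal L$ is irreducible.

Call a finite subset of $\mathbb C^\times$ *open-ended* if it has no nonempty subset stable under multiplication by $t$. This is automatic in case (G).

**Proposition 4.2.** *There is an isomorphism of $Z$-algebras $\mathcal O(\mathcal L)\cong\mathcal B$. Let $\mathfrak m$ be a point of $\mathcal L$ at which the spectrum of $X$ or of $L$ is open-ended. Then $\dim\Delta/\mathfrak m\Delta\le m!$.*

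*Proof.* **Generators.** Let $\mathcal R\subset\mathcal O(\mathcal L)$ be generated by the symmetric Laurent polynomials in the eigenvalues of $X$ and by the functions $wX^iL^jv$. By [LP], $\mathcal O(\mathcal L)$ is generated by $\det X^{-1}$ and the traces of words in $X$, $L$ and $vw$.

Reordering with (4.1) and induction on length show that $w\omega v\in\mathcal R$ for every word $\omega$ in $X$ and $L$. They also reduce the remaining traces, modulo $\mathcal R$, to the functions $\operatorname{tr}X^iL^j$ with $i\ge1$. Moving one factor $X$ around the trace gives $(1-t^j)\operatorname{tr}X^iL^j\in\mathcal R$. If $t^j=1$, then $L^j$ is a scalar. Hence $\mathcal R=\mathcal O(\mathcal L)$. By (4.3), the exponents $j<n$ suffice.

**The isomorphism.** For $z\in\Omega$, each joint eigenvalue of the $h_a$ defines a point of $\mathcal L$. So $\mathcal O(\mathcal L)$ acts diagonally on $\mathcal P$. By (4.2), the functions $wX^iL^jv$ with $j<n$ are related to the Laurent coefficients of $\tau_{\Lambda^1},\dots,\tau_{\Lambda^n}$ at infinity by a triangular substitution. Since $\Omega$ is Zariski dense, we obtain a surjection $\mathcal O(\mathcal L)\to\mathcal B$.

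The algebra $\mathcal B$ contains $Z$ and is finite over it, so it has dimension $m$. It remains to show that $\mathcal L\to\operatorname{Spec}Z$ has finite generic fibres. Over a point $z\in\Omega$, diagonalise $X$. As $L$ is invertible, all entries of $v$ are nonzero, and we can normalise them to be $1$. The point is then determined by $h=(h_a)$. The coefficients of the characteristic polynomial of $L$ are homogeneous in $h$. In the triangular limit their only common zero is $h=0$, so the same holds on $\Omega$. Fixing their values thus leaves finitely many $h$.

**Smoothness.** Take a point of $\widetilde{\mathcal L}$ above $\mathfrak m$, and let $U\subset\mathbb C^m$ be generated from $v$ by $X$ and $L$. On $\mathbb C^m/U$ these operators are invertible and satisfy $LX=tXL$, so both spectra there are stable under $t$. The assumption gives $U=\mathbb C^m$. Hence all stabilisers above $\mathfrak m$ are trivial, and the orbits there are closed. By Luna's theorem [Lu], $\mathcal L$ is smooth at $\mathfrak m$.

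**Freeness.** Since $\Delta$ is free over $Z$, its localisation at $\mathfrak m$ has depth $m$. It is therefore free over the regular local ring $\mathcal B_{\mathfrak m}$, by the Auslander–Buchsbaum formula.

The image of $\mathcal B\otimes_Z\mathbb C(z)$ in $\operatorname{End}(\mathbb C(z)\otimes\mathcal P)$ contains the $h_a$. As their joint spectrum is simple, $\mathcal B$ has degree at least $\dim\mathcal P$ over $Z$. So $\Delta$ has rank at most $m!$ over $\mathcal B$. ∎

## 5. Completeness of the quantum Hamiltonians

### 5.1. Multiplicity spaces

**Theorem 5.1.** *In cases (G) and (R), let $\lambda,\mu,\nu$ be any admissible weights. The operators $\Theta_{k,j}$ commute on $\mathcal H=\operatorname{Hom}(V_\nu,V_\lambda\otimes V_\mu)$ and have a cyclic vector. Thus they generate a maximal commutative subalgebra of $\operatorname{End}\mathcal H$, of dimension $\dim\mathcal H$.*

*If $q>0$ and $q\neq1$, they are self-adjoint and their joint spectrum is simple.*

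*Proof.* Tensoring $V_\mu$ with a power of the determinant only rescales the $\Theta_{k,j}$. So we may assume $\mu_n=0$, and also $m=|\mu|\ge1$ and $\mathcal H\ne0$. The contents of $\mu$ form an interval. In case (R) it lies between $2-n$ and $\ell-n-1$, so it has at most $\ell-2$ elements. Therefore Lemma 2.1 applies to this interval, and the corresponding set of powers of $t$ is open-ended.

Commutativity follows from Proposition 3.2 and Lemma 3.3. For cyclicity, it suffices to show that $\dim\mathcal H/\mathfrak m\mathcal H\le1$ for every maximal ideal $\mathfrak m\subset\mathcal B$ in the support of $\mathcal H$.

At such a point, the spectrum of $X$ is given by the contents of $\mu$. Put $E=\Delta/\mathfrak m\Delta$. Proposition 4.2 gives $\dim E\le m!$. By Lemma 2.1, $E$ is then a simple $\mathbb H$-module of dimension $m!$. By (3.2),
$$(\mathcal H/\mathfrak m\mathcal H)^*=(S\otimes_{\mathsf H^X}E)^*=\operatorname{Hom}_{(\mathsf H^X)^{\rm op}}(S,E^*).$$

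Now use $\varpi$ to turn right modules into left modules. The module $E^*$ becomes a simple $\mathbb H$-module $E^\vee$ of dimension $m!$. The module $S$ becomes a simple $\mathsf H^Y$-module with the same character as $\mathcal P_{\mu/0}$, hence isomorphic to it. Thus
$$(\mathcal H/\mathfrak m\mathcal H)^*=\operatorname{Hom}_{\mathbb H}(\Delta',E^\vee),\qquad \Delta'=\mathbb H\otimes_{\mathsf H^Y}\mathcal P_{\mu/0}.$$

We apply Sections 3 and 4 a second time, to $\Delta'$. Its algebra $\mathcal B'$ is generated by central elements of $\mathbb H$, and these act on $E^\vee$ by scalars. So all homomorphisms $\Delta'\to E^\vee$ factor through $\Delta'/\mathfrak m'\Delta'$, for a single maximal ideal $\mathfrak m'\subset\mathcal B'$. This time it is the spectrum of $L$ that is given by the contents of $\mu$. Proposition 4.2 gives $\dim\Delta'/\mathfrak m'\Delta'\le m!$. Since $E^\vee$ is simple of dimension $m!$, the space of homomorphisms has dimension at most one.

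Finally, let $q>0$. Both entries of the bracket (2.1) are self-adjoint by §2.1(5), and so is $\Theta_{k,j}$. Commuting self-adjoint operators with a cyclic vector have simple joint spectrum. ∎

### 5.2. Arbitrary quivers and the spin RS model

Let $q>0$, $q\ne1$. Fix a quiver $Q$, a dimension vector $\alpha$ and integers $\sigma_i$. We use $U_q(\mathfrak{gl}_{\alpha_i})$ at the vertex $i$. The definition (2.1) also makes sense when $\alpha_i=1$, and then all multiplicities are at most one.

To an arrow $a:i\to j$, assign a partition $\lambda_a$ with at most $\min(\alpha_i,\alpha_j)$ rows. Attach $V_{\lambda_a}^*$ to its tail and $V_{\lambda_a}$ to its head. If $\alpha_i=\alpha_j$ and the arrow is required to be invertible, allow all dominant weights. At each vertex $i$, order the attached objects as $U_{i,1},\dots,U_{i,r_i}$ and choose a bracketing of their product. The space of states is
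$$\mathbb S=\bigoplus_{(\lambda_a)}\ \bigotimes_i\operatorname{Hom}\big(\det{}^{\sigma_i},\,U_{i,1}\otimes\cdots\otimes U_{i,r_i}\big).$$
By the Cauchy formula, this is the $q$-deformation of the space of semi-invariants of weight $\sigma$ on $\operatorname{Rep}(Q,\alpha)$. As in [J], the double braidings quantise the factors $(1+aa^*)^{\pm1}$ of the multiplicative moment map. Each bracket $(M\otimes N)$ gives operators $\Theta_{k,j}$ on $\mathbb S$.

**Corollary 5.2.** *For all $Q$, $\alpha$, $\sigma$ and all bracketings, these operators commute, are self-adjoint, and have simple joint spectrum on $\mathbb S$.*

*Proof.* By naturality, $\mathbb S$ is an orthogonal sum of tensor products of multiplicity spaces, one for each bracket. The operators of a bracket act only on its own factor. The scalars (2.2) determine all the weights involved, so they separate the summands. Theorem 5.1 applies to each factor. ∎

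For the spin RS model, take an invertible loop at a vertex of dimension $n$, and $d$ arrows into it from a vertex of dimension one. The summands of $\mathbb S$ are
$$\operatorname{Hom}\big(V_\lambda\otimes\det{}^\sigma,\ V_\lambda\otimes N\big),\qquad N=S^{m_1}\otimes\cdots\otimes S^{m_d}.$$
The bracket $(V_\lambda\otimes N)$ quantises the family $\operatorname{tr}(B+\eta A^{-1}BA)^j$ of [F, §5.2], which contains the spin RS Hamiltonian. The brackets inside $N$ complete it. For $d=1$, these are the intertwiners that produce Macdonald polynomials in [EK].

### 5.3. The compact case

Let $q=e^{\pi i/\ell}$. The $\Theta_{k,j}$ need not be self-adjoint, so we deform them. By [IO], the element
$$K(x)=(Y_1-x)(1-xY_1)^{-1}$$
satisfies the reflection equation
$$R_1(x/y)K(x)R_1(xy)K(y)=K(y)R_1(xy)K(x)R_1(x/y).\tag{5.1}$$
Starting from $K(x_1)$, define recursively
$$K(x_1,\dots,x_k)=K(x_1,\dots,x_{k-1})\,R_{k-1}(x_1x_k)\cdots R_1(x_{k-1}x_k)\,K(x_k).$$
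On $M\otimes\Lambda^k$, put $\mathbf K_M(x)=\mathsf a_kK(x,tx,\dots,t^{k-1}x)\mathsf a_k$. Given $\xi\in\mathbb C^\times$, define $\mathbf K_N(x)$ on $(\Lambda^k)^*\otimes N$ in the same way, using $T'_a$ and $\xi Y_1'$. Set
$$\mathcal T_k(x)=\big\langle\mathbf K_M(x),\ \mathbf K_N(q^nt^{1-k}x^{-1})\big\rangle,\qquad 1\le k\le n .$$

**Theorem 5.3.** *Let $q=e^{\pi i/\ell}$, and let $\xi$ be a transcendental number of modulus one. On every fusion multiplicity space $\mathcal H$, the operators $\mathcal T_k(x)$ commute, are self-adjoint for $|x|=1$ away from their poles, and have simple joint spectrum. For a given $\mathcal H$, the same holds for all but finitely many $\xi$ of modulus one.*

*Proof.* Commutativity is proved in §A.4.

For parameters of modulus one, the factors $R_a(u)$ and $K(x)$ are self-adjoint, because $T_a$ and $Y_1$ are unitary. Taking the adjoint of $K(x_1,\dots,x_k)$ therefore reverses the order of the parameters. By (A.5), this does not change $\mathbf K_M(x)$ or $\mathbf K_N(x)$. So $\mathcal T_k(x)$ is self-adjoint.

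It remains to find a cyclic vector. Put $q^nt^{1-k}x^{-1}=\xi u$ and let $\xi\to\infty$. Then $x\to0$, and $\mathbf K_M(x)$ tends to a nonzero multiple of $D_{M,\Lambda^k}$. In $\mathbf K_N(\xi u)$, each crossing tends to $T_a'^{-1}$, while
$$-\xi u_j\,\frac{\xi Y_1'-\xi u_j}{1-\xi^2u_jY_1'}\ \longrightarrow\ 1-u_jY_1'^{-1},\qquad u_j=t^{j-1}u .$$
By (A.3), $(\xi u)^k\mathbf K_N(\xi u)$ tends to a nonzero multiple of $\prod_j(1-uY_j'^{-1})$. Hence $(\xi u)^k\mathcal T_k(x)$ tends to a nonzero multiple of $\sum_j(-u)^j\Theta_{k,j}$.

Choose $n+1$ distinct nonzero algebraic values of $u$. We obtain finitely many operators that are rational in $\xi$, with algebraic coefficients in a suitable basis. At $\xi=\infty$ they have a cyclic vector, by Theorem 5.1. This is a Zariski open condition, so it fails for at most finitely many $\xi$, all of them algebraic. The operators $\mathcal T_k(x)$ with $|x|=1$ span the whole family, and the theorem follows. ∎

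The space of $SU(n)$ conformal blocks of level $\ell-n$ on a marked surface is described by a pants decomposition [T2]. It is the orthogonal sum, over labellings of the curves, of tensor products of fusion multiplicity spaces. On each pair of pants we lift the labels so that $\lambda_n=\mu_n=0$, and apply Theorem 5.3.

**Corollary 5.4.** *Fix a transcendental $\xi$ of modulus one. For every $n$, every level and every marked surface, a parametrised pants decomposition determines an orthonormal basis of the $SU(n)$ conformal blocks, up to order and phases. It is the joint eigenbasis of the curve labels and of the operators $\mathcal T_k(x)$ of the pairs of pants.* ∎

### 5.4. Final remarks

For general complex $q$, Theorem 5.1 asserts cyclicity and not diagonalisability. We do not know whether exceptional values of $\xi$ on the unit circle occur in Theorem 5.3.

The space $\mathbb S$ corresponds to integral values of the deformation parameters of the MQV. The families of [F] built from paths around the whole cyclic quiver, and the elliptic models of [KZ], are not treated here.

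## Appendix A. Calculations with braids

### A.1. Fusion

**Lemma A.1.** *Let $u$ be a vector in a module over the Hecke algebra on $k+1$ strands, with $J_au=\zeta_au$ for $a\le k$. Then*
$$R_1(x/\zeta_1)\cdots R_k(x/\zeta_k)\,u=\frac{T_1\cdots T_k-x\,(T_k\cdots T_1)^{-1}}{1-x}\,u .$$

*Proof.* Multiplying by $T_k\cdots T_1$, we must obtain $(1-x)^{-1}(J_{k+1}-x)u$. This is clear for $k=1$. Since $T_k$ commutes with $J_1,\dots,J_{k-1}$, the induction hypothesis applies to $R_k(x/\zeta_k)u$. It remains to compute
$$T_k(J_k-x)\Big(T_k+\frac{(q-q^{-1})x}{\zeta_k-x}\Big)u=\big(J_{k+1}-xT_k^2+(q-q^{-1})xT_k\big)u=(J_{k+1}-x)u.\qquad∎$$

On $W_k$ we have $J_a=\gamma^{1-a}$. So on $W_k\otimes V$,
$$R_{W_k}(u)=R_1(u)R_2(\gamma u)\cdots R_k(\gamma^{k-1}u).\tag{A.1}$$

### A.2. Proof of Lemma 3.1

By (A.1), the Yang–Baxter equation holds with $R_W$ in place of $R$. It shows that $\tau_W(x)$ commutes with $\phi_a=R_a(z_{a+1}/z_a)s_a$. It is therefore enough to compute the residue at $x=z_m$.

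Write $W=W_k$ and $W'=W_{k-1}$, and let $\iota:W\to V\otimes W'$ be the inclusion. For $k\ge2$, the leftmost factor of $R_{W'}(\gamma)$ in (A.1) is $R_1(\gamma)$, which is proportional to the projector onto $W_2$. Hence $R_{W'}(\gamma)=\iota p$ for some $p:W'\otimes V\to W$. For $k=1$ we take $p=1$. From (A.1) and the Yang–Baxter equation, we get
$$\operatorname*{Res}_{x=z}R_W(x/z)=-(q-q^{-1})z\,(1\otimes p)(\iota\otimes1),$$
$$R_W(u)(p\otimes1)=(1\otimes p)\,R_{W'}(\gamma u)\,R_V(u).$$

Let $\mathcal K^\circ$ denote $\mathcal K$ for the first $m-1$ strands. The second identity and the naturality of the braiding give
$$\mathcal K^\circ_W(x)\,p=p\;\mathcal K^\circ_{W'}(\gamma x)\,c_{V,W'}\,\mathcal K^\circ_V(x)\,c_{V,W'}^{-1}.\tag{A.2}$$

Now $\tau_W(x)=\operatorname{tr}_W\big(R_W(x/z_m)\mathcal K_W^\circ(x)c_{V,W}\big)$. Take the residue at $z_m$, and move $p$ around the trace and through the braiding. The last strand $V$ then closes to a curl, which contributes $q^n$. We obtain
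$$\operatorname*{Res}_{x=z_m}\tau_W(x)=(1-t)q^{n-1}z_m\operatorname{tr}_{W'}\big(\iota\,\mathcal K_W^\circ(z_m)\,p\,c_{V,W'}\big).$$
By (A.2), the trace on the right equals
$$\operatorname{tr}_{W'}\big(R_{W'}(\gamma)\,\mathcal K^\circ_{W'}(\gamma z_m)\,c_{V,W'}\big)\,\mathcal K_V^\circ(z_m)=\tau_{W'}(\gamma z_m)\,\mathcal K^\circ_V(z_m).$$
The operator $\mathcal K_V^\circ(z_m)$ is (2.3). The case $k=1$ now gives the formula for $h_m$, and the general case gives (3.1). ∎

### A.3. Proof of Lemma 3.3

Let $N=V_\mu$. Let $P\in S$ be the projection along a path, so that $PJ_a=\zeta_aP$, where the $\zeta_a$ are the powers of $t$ given by the contents. Since $P$ generates $S$, the map $f\otimes p\mapsto f(\zeta)Pp$ from $\Delta$ to $\mathcal H$ is onto. It is $\mathcal B$-linear, and $Z$ acts on $\mathcal H$ by scalars. So we must compute $P\,\tau_{\Lambda^k}(x)$ at $z=\zeta$.

On $N\otimes V^{\otimes k}$, put $G_1=D_{N,V}$, $G_{j+1}=T_jG_jT_j$ and $\beta_j=T_1\cdots T_{j-1}$. On $N\otimes\Lambda^k$ we have
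$$\prod_{j=1}^k\big(1-t^{j-1}x\,\beta_j^{-1}G_1^{-1}\beta_j\big)=\prod_{j=1}^k\big(1-xG_j^{-1}\big).\tag{A.3}$$
To see this, apply the factors from right to left. When the $j$-th factor is reached, the vector is still antisymmetric in the first $j$ strands. On such a vector, $\beta_j^{-1}G_1^{-1}\beta_j$ acts as $t^{1-j}G_j^{-1}$.

The transpose of Lemma A.1 says that
$$P\,R_m(x/\zeta_m)\cdots R_1(x/\zeta_1)=(1-x)^{-1}(1-xG_1^{-1})\,c_{V,N}\,P .$$
Use (A.1) to apply this to each of the $k$ strands of $\Lambda^k$, and move the braidings to the right. With (A.3), we find
$$P\,\tau_{\Lambda^k}(x)=\prod_{j=1}^k(1-t^{j-1}x)^{-1}\ \operatorname{tr}_{\Lambda^k}\Big(\prod_{j=1}^k(1-xG_j^{-1})\,D_{M\otimes N,\Lambda^k}\Big)P .$$

The elements $\mathsf a_k\big(\prod_{i\in I}G_i^{-1}\big)\mathsf a_k$ with $|I|$ fixed differ by powers of $t$. Their sum is a $t$-binomial coefficient times any one of them, up to a power of $t$. This coefficient is nonzero, as $k\le n<\ell$ in case (R).

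For the coefficient of $x^{k-j}$, choose $I=\{j+1,\dots,k\}$. This unlinks the last $k-j$ strands from $N$. With $U=V^{\otimes j}$ and $U'=V^{\otimes(k-j)}$, the coefficient is a nonzero multiple of
$$\operatorname{tr}_U\Big(c_{U,N}\ \operatorname{tr}_{U'}\big(\mathsf a_kD_{M,U\otimes U'}\big)\ c_{N,U}\Big).\tag{A.4}$$
In the same way, we may replace $e_j$ in (2.1) by $Y_1'^{-1}\cdots Y_j'^{-1}$, and then by $D_{U^*,N}^{-1}$. The first $j$ strands then encircle both $M$ and $N$, and the others encircle only $M$. This is again (A.4). So $\Theta_{k,j}$ is also a nonzero multiple of (A.4). ∎

### A.4. Commutativity in Theorem 5.3

Attach a parameter to each strand. A crossing of strands with parameters $a$ and $b$, read from left to right at the bottom, has weight $R(a/b)$. A reflection that changes $1/x$ into $x$ has weight $K(x)$. By the Yang–Baxter equation and (5.1), the weight of a reduced diagram depends only on its signed permutation.

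Call a block of $k$ adjacent strands *increasing* if its parameters are $x,tx,\dots,t^{k-1}x$, and *decreasing* if they come in the opposite order. The half twist from a decreasing block to an increasing one is a nonzero multiple of $\mathsf a_k$. This follows by induction from the factorisation of $R_{W'}(t)$ in §A.2. Moving the half twist along the block gives
$$F^{\uparrow}\mathsf a_k=\mathsf a_kF^{\downarrow}\tag{A.5}$$
for any reduced diagram $F$ in which the block moves as a whole. Thus an increasing block preserves the image of $\mathsf a_k$, a decreasing block preserves its kernel, and both induce the same operator on $\Lambda^k$. We call the induced operators *fused*. They satisfy the reflection equation.

On $V\otimes V\otimes V^*\otimes V^*$, close the two inner strands of $R(u)\otimes R'(v)$ by a cup and a cap. The skein relation gives
$$\mathrm{cup}\circ\mathrm{cap}+\frac{(q-q^{-1})(q^n-uvq^{-n})}{(1-u)(1-v)}\,\mathrm{id}.$$
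The second term vanishes when $uv=q^{2n}$. Apply this repeatedly, starting from the innermost pair of crossings. We get
$$\mathcal T_k(x)\,\mathcal T_l(y)=\big\langle\,\mathbf K_M(x)\,\mathbf R\,\mathbf K_M(y),\ \mathbf K_N(x')\,\mathbf R'\,\mathbf K_N(y')\,\big\rangle,\tag{A.6}$$
where $x'=q^nt^{1-k}/x$ and $y'=q^nt^{1-l}/y$. Here $\mathbf R$ crosses the two blocks with parameters $x_iy_j$, where $x_i=t^{i-1}x$ and $y_j=t^{j-1}y$. Its mirror image $\mathbf R'$ has parameters $q^{2n}/(x_iy_j)$.

The order of the parameters inside each block can be chosen freely. In $\mathbf R$, take the block with the projector at the bottom to be increasing, and the block with the projector at the top to be decreasing. By (A.5), the projectors propagate to all four ends of $\mathbf R$. They then slide along the inner cups and caps to $\mathbf R'$. So both crossings in (A.6) may be taken to be fused.

By the fused reflection equation, exchanging $(k,x)$ and $(l,y)$ in the left entry of (A.6) amounts to multiplying it at the top by a fused crossing with parameters $x_i/y_j$, and at the bottom by the inverse of such a crossing. In the right entry the same holds with parameters $y_j/x_i$. Slide the latter crossings over the caps and cups. Since $R(u)R(u^{-1})$ is a scalar, the crossings at the top combine to a scalar, and those at the bottom combine to its inverse. Hence (A.6) is symmetric for generic $x$ and $y$, and so identically. ∎
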